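\documentclass[11pt]{article}
\usepackage{times,amsmath,amssymb,amsthm,mathtools,framed}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\lst}{list}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rep}{rep}
\newcommand{\tO}{\tilde{O}}

\title{Massively Parallel Connected Components\\ below the $\log\log n$ Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized algorithm that finds the connected components of a graph with $n$ vertices, $m$ edges and maximum component diameter $d$ in
\[
O\!\left(\log d\cdot\Big(1+\frac{\log\log\log n}{\log\log d}\Big)\right)
\]
rounds with high probability. It runs in the massively parallel computation (MPC) model with $n^\delta$ words per machine, for any fixed $\delta>0$, and $O(m+n)$ words in total. The bound is $O(\log d\cdot\log\log\log n)$, and it is also $O(\log d+(\log\log n)^\varepsilon)$ for every fixed $\varepsilon>0$.

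On sparse graphs the best published bound is $O(\log d+\log\log n)$, due to Behnezhad et al.\ [FOCS'19]. We improve the dependence on $n$ exponentially. We also reach the conditionally optimal $O(\log d)$ rounds whenever $d\ge 2^{(\log\log n)^\varepsilon}$, where their algorithm needs $d\ge 2^{\varepsilon\log\log n}$.

The algorithm runs recursively on many random edge samples at once. It uses the results to compress the neighborhoods that are too large for graph squaring.
\end{abstract}

\section{Introduction}

The classical parallel algorithms for connected components take $O(\log n)$ time \cite{SV82,Reif84,HZ96}. In the MPC model with sublinear local memory this is believed to be optimal in the worst case: the \emph{two-cycle conjecture} says that $\Omega(\log n)$ rounds are needed to tell one long cycle from two. Cycles, however, have huge diameter. If every component has diameter at most $d$, then repeated squaring takes only $O(\log d)$ rounds. Its drawback is that the square of a sparse graph can be dense.

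Andoni, Song, Stein, Wang and Zhong \cite{ASSWZ18} showed how to exploit a small diameter within linear total memory, in $O(\log d\cdot\log\log_{m/n}n)$ rounds. Behnezhad, Dhulipala, Esfandiari, {\L}\k{a}cki and Mirrokni \cite{BDELM19} improved this to $O(\log d+\log\log_{m/n}n)$. Liu, Tarjan and Zhong \cite{LTZ20}, whose paper is our starting point, obtained the same bound on a CRCW PRAM. Coy and Czumaj \cite{CC22} obtained it deterministically in MPC; see also \cite{FGG22}. Under the two-cycle conjecture, $\Omega(\log d)$ rounds are necessary \cite{BDELM19,CC22}.

The remaining gap is the term $\log\log n$. On sparse graphs it dominates as soon as $d=(\log n)^{o(1)}$. Balliu, Latypov, Maus, Olivetti and Uitto \cite{BLMOU23} single out its removal as a major open question, and they remove it for forests. The term also appears in bounds stated in terms of the spectral gap \cite{ASW19,FLS24}. For general graphs it has been beaten in the stronger adaptive MPC model \cite{LLMU23}, but to our knowledge no published algorithm beats it in MPC itself.

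\begin{quote}
\emph{With linear total memory, must graphs of small diameter pay $\log\log n$ rounds on top of $\log d$?}
\end{quote}

We show that they need not. The term can be replaced by any fixed positive power of itself, or traded for a factor $\log\log\log n$.

\subsection{Computation Model and Main Results}

In the MPC model \cite{KSV10,GSZ11,BKS17} the input is spread over machines that hold $O(n^\delta)$ words of $O(\log n)$ bits each. In a round, each machine computes locally and then sends and receives $O(n^\delta)$ words. The \emph{total memory} is the sum of the local memories. By the diameter of a graph we mean the largest diameter of a component. To simplify statements we assume $d\ge4$.

\begin{theorem}[Connected Components]\label{main}
For every fixed $\delta\in(0,1)$ there is a randomized MPC algorithm with local memory $O(n^\delta)$ and total memory $O(m+n)$ that computes the connected components of any graph. With high probability it takes
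\[
O\!\left(\log d\cdot\Big(1+\frac{\log\log\log n}{\log\log d}\Big)\right)
\]
rounds. It does not need to know $d$, its output is always correct, and its local computations take polynomial time.
\end{theorem}

\begin{theorem}[Additive Form]\label{additive}
For every fixed $\varepsilon>0$, the same algorithm takes $O(\log d+(\log\log n)^\varepsilon)$ rounds with high probability.
\end{theorem}

Thus the algorithm is optimal under the two-cycle conjecture for all $d\ge2^{(\log\log n)^\varepsilon}$. For an example at the other end, take a sparse graph with $d=\log\log n$. Both \cite{BDELM19} and plain label propagation give $O(\log\log n)$ rounds, whereas Theorem~\ref{main} gives $o((\log\log\log n)^2)$.

We do not obtain $O(\log d)$ rounds for every $d$. Our algorithm also uses sorting and nontrivial local computation, so it does not improve the PRAM bound of \cite{LTZ20}.

\subsection{Related Work and Technical Overview}

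\subsubsection{Related Work}

The algorithms of \cite{ASSWZ18,BDELM19,LTZ20} give each vertex a memory \emph{budget}. A vertex with budget $b$ and few neighbors can afford to square the graph around itself. A vertex with $b^{\Omega(1)}$ neighbors instead finds a randomly chosen leader among them, and leaders are rare enough to receive budget $b^{1+\Omega(1)}$. Budgets are indexed by \emph{levels}, of which there are $\Theta(\log\log n)$. In $O(1)$ rounds, each short piece of a path either shrinks or rises by one level. A potential function on the path, introduced in \cite{BDELM19} and corrected in \cite{LTZ20}, then gives $O(\log d+\log\log n)$ rounds. We keep this framework.

We borrow two other general ideas. One is to solve a random sample of the edges and use the solution to filter the rest, as in Karger, Klein and Tarjan \cite{KKT95}. The difficulty in our setting, pointed out by Farhadi, Liu and Shi \cite{FLS24}, is that sampling can increase the diameter enormously. The other is to certify that two vertices are connected by a common member of two short lists, as in the 2-hop labels of Cohen, Halperin, Kaplan and Zwick \cite{CHKZ03}.

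\subsubsection{Our Contributions}

We construct an $O(1)$-round \emph{step of gain $g$}: each short piece of a path either shrinks or rises by $g$ levels. Let $D$ be an upper bound on the diameter. We show that $O(\log D)$ rounds of preprocessing multiply the available gain by $\log D$. After $O(1+\log\log\log n/\log\log D)$ repetitions, one step spans all relevant levels. There are three ingredients.

\paragraph{Compressing neighborhoods.}
Fix a breadth-first forest, which the algorithm never sees, and sample the edges of the graph. Since the forest is shallow, any set of vertices in one component splits into few groups such that a noticeable fraction of each group reaches a common ancestor along sampled edges. Suppose that these lucky vertices know a name for that ancestor. By probing random neighbors, a vertex $a$ then learns a short list $Z(a)$ that names an ancestor of almost every neighbor $x$. The vertex $x$ does not know its own ancestors. But it knows that about $D$ names hit almost all lists of its neighbors, and it can search for such a set $W(x)$. The edge $\{a,x\}$ can now be routed through a member of $Z(a)\cap W(x)$. This lets us shorten paths without squaring the graph. The edges for which it fails are so rare that we can explore around them by brute force.

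\paragraph{Agreeing on names.}
Running steps on the sample brings the lucky descendants of a vertex close together, or else takes them to a much higher level. Closeness does not give them a common name, because the sample may have huge diameter and their neighborhoods may differ. We show that when they cannot agree, each of them obtains a label that is, on average, shared by far more vertices than their own number. We then apply the grouping argument to the set of vertices sharing a label. For a typical member, this yields a \emph{strictly higher ancestor of its own}, where we try again. There are at most $D+1$ attempts, and doubling performs them in $O(\log D)$ rounds. We call the resulting data structure an \emph{oracle}.

\paragraph{Recursion.}
A sparse sample has a large budget from the outset. So the oracle for level $\ell$ can start at level $\ell-O(\log D)$, without waiting for the main computation to get there, and the oracles for all levels can be built simultaneously. Running $O(\log D)$ steps of gain $g$ on the samples gives oracles that support steps of gain $g\log D$.

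\section{Preliminaries}

Logarithms are binary. We assume that the input is simple, that $n$ is large and that $\delta\le1/2$, and we omit rounding where it is harmless. We write $S=\Theta(m+n)$ for a bound on the number of edges. The notation $\tO$ hides a power of $\log n$ whose exponent is an absolute constant.

Each random event that we claim \emph{with high probability} (w.h.p.) fails with probability at most $n^{-c}$, for a constant $c$ of our choice. The number of such events is bounded by a fixed polynomial in $n$, so we take union bounds silently. The letter $C$ denotes a large constant depending on $c$.

\subsection{Framework}

Let $G$ be the graph whose components we want. Our data structures relate vertices of $G$ to each other: as ends of an auxiliary edge, by a map, or through a list. A structure is \emph{safe} if it relates only vertices in the same component of $G$. We build every structure by following edges of $G$ and earlier structures, so all of them are safe, whatever the random choices are.

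To \emph{apply} a map $\pi$ to a graph is to replace each vertex $v$ by $\pi(v)$ and each edge $\{u,v\}$ by $\{\pi(u),\pi(v)\}$, discarding loops and duplicates. Adding safe edges to $G$ and applying safe maps neither merges nor splits components, and does not increase the diameter. We say that $G$ is \emph{reduced} to any graph obtained by these operations and by setting aside isolated vertices. We maintain the composite map, so solving the reduced graph solves $G$.

The \emph{budget} of level $\ell\ge0$ is
\[
b_\ell\coloneqq 2^{1.01^\ell},\qquad\text{so that } b_{\ell+1}=b_\ell^{1.01}.
\]
A \emph{leveled graph} is a graph on a subset of $V(G)$, with safe edges, in which each vertex $v$ has an integer level $\ell(v)\ge0$. It has \emph{size} $M$ if it has at most $M$ edges and, for every $\ell$, at most $M/b_\ell$ vertices of level at least $\ell$. Sizes are upper bounds. All sizes that we use satisfy $n^{0.9}\le M=O(S)$.

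A walk may stay at a vertex, so it can be padded to any greater length. In the next definition, $\ell^*\le\infty$ is a fixed \emph{cap}.

\begin{definition}\label{def:step}
A \emph{step of gain $g$} turns a leveled graph $H$ into a leveled graph $H'$ together with a safe map $\pi\colon V(H)\to V(H')$. The map does not decrease levels, and it sends adjacent vertices to equal or adjacent vertices. Moreover, for every walk $v_0,\dots,v_{11}$ in $H$ with maximum level $\ell$, one of the following holds in $H'$:
\begin{enumerate}
\item[(i)] every $\pi(v_i)$ has level at least $\min\{\ell+g,\ell^*\}$;
\item[(ii)] $\pi(v_0)$ and $\pi(v_{11})$ are joined by a walk of length at most $3$ whose vertices have level at least $\ell$.
\end{enumerate}
\end{definition}

The following is a version of the potential argument of \cite{BDELM19,LTZ20}.

\begin{lemma}\label{lem:progress}
Let all levels in $H$ be at least $\ell_0$, and let $u,v$ be at distance at most $D$ in $H$. Perform $t$ steps of gain $g$, with composite map $\pi$. Then $\pi(u)$ and $\pi(v)$ are at distance at most $5$, or $\pi(u)$ has level at least $\min\{\ell^*,\ \ell_0+g(t-\log D)\}$.
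\end{lemma}

\begin{proof}
Give a vertex of level $\ell$ the potential $\phi_\ell=2^{-(\ell-\ell_0)/g}$ if $\ell<\ell^*$, and $\phi_\ell=0$ otherwise. The potential of a walk is the sum over all its positions but the last. We maintain a walk from the image of $u$ to the image of $v$, initially of potential at most $D$. If its length is ever at most $5$, we are done, since steps do not increase distances.

Otherwise, cut the walk into blocks of lengths between $6$ and $11$, and apply Definition~\ref{def:step} to each padded block. In case (i), replace the block by its image, which at least halves each term. In case (ii), replace it by the short walk. Then at least six terms, each at least $\phi_\ell$, give way to at most three terms, each at most $\phi_\ell$. So every step halves the potential. At the end, $\pi(u)$ has potential at most $D2^{-t}$, which is the stated bound on its level.
\end{proof}

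\subsection{Building Blocks}

Sorting and prefix sums take $O(1)$ rounds and linear memory \cite{GSZ11}. Hence so do removing duplicates, aggregating by key, answering a batch of lookups, copying lists, and sampling from lists, where memory is measured by the input plus the output. In particular, for constant $r$, every vertex can learn the best one-word item held within distance $r$ of it. The operation $\textsc{pull}(r)$ maps each vertex to a vertex of highest level within distance $r$ and applies this map. It plays the role of \textsc{maxlink} in \cite{LTZ20}.

We amplify constant success probabilities by \emph{packed trials}. Suppose that in one trial each vertex draws a random bit and needs the OR of the bits of its neighbors. Then $C\log n$ independent trials fit in $O(1)$ words per edge. We can count the outcomes of all trials and keep the best one in $O(1)$ rounds.

\section{A Basic Algorithm}

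This section gives a variant of the algorithms of \cite{BDELM19,LTZ20}. We need a version that can be started and stopped at any level, without an initial phase of $\log\log n$ rounds.

\begin{framed}
\noindent\textsc{basic-step}:
\begin{enumerate}
\item $\textsc{pull}(11)$.
\item For each $\ell$, let $H_\ell$ be the subgraph induced by the vertices of level $\ell$, and let $s=b_\ell^{1/12}$. A vertex of $H_\ell$ is \emph{heavy} if it has more than $s$ neighbors in $H_\ell$. Join the ends of every walk of length $11$ in $H_\ell$ that contains no heavy vertex.
\item For each $\ell$, choose at most $|V(H_\ell)|/\sqrt s$ vertices of $H_\ell$ so that each heavy vertex is chosen or has a chosen neighbor. Raise the chosen vertices by one level.
\item $\textsc{pull}(12)$.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:basic}
Let $H$ have size $M$ and all levels at least $\ell_0$, where $\ell_0$ exceeds a large constant. W.h.p.\ \textsc{basic-step} is a step of gain $1$ for every cap, takes $O(1)$ rounds and $O(M)$ memory, and returns a graph of size $(1+O(b_{\ell_0}^{-0.03}))M$.
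\end{lemma}

\begin{proof}
For line 3, choose each vertex with probability $(\ln s)/s$, and add the heavy vertices with no chosen neighbor. In expectation this takes at most a $(1+\ln s)/s$ fraction of $H_\ell$. By Markov's inequality a trial succeeds with probability at least $1/2$. We use packed trials and select one for each level.

Take a walk of length $11$ with maximum level $\ell$. After line 1 all its vertices have level at least $\ell$. If one has a higher level or is heavy, then after line 3 all are within distance $12$ of a vertex of level at least $\ell+1$, and (i) holds. Otherwise line 2 joins the ends, and (ii) holds.

At level $\ell$, line 2 lists at most $(M/b_\ell)(s+1)^{11}=O(Mb_\ell^{-1/12})$ walks. Line 3 raises at most $Mb_\ell^{-1-1/24}\le b_\ell^{-0.03}M/b_{\ell+1}$ vertices. The sum of the first bound over $\ell\ge\ell_0$ is dominated by its first term, which gives the size and memory bounds.
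\end{proof}

Let $\ell_\infty=O(\log\log n)$ be the least level whose budget is at least $n^3$.

\begin{lemma}\label{lem:reduce}
Let $0\le\ell\le\ell'\le\ell_\infty$. Let $G$ have $O(S)$ edges, $O(S/b_\ell)$ vertices and diameter at most $D$. W.h.p., in $O(\log D+\log\log\log n+\ell'-\ell)$ rounds and $O(S)$ memory, we can reduce $G$ to a graph with $O(S)$ edges and $O(S/b_{\ell'})$ vertices. For $\ell'=\ell_\infty$ this computes the components.
\end{lemma}

\begin{proof}
Let $\ell_0$ be the least level with $b_{\ell_0}\ge(\log D+\ell_\infty)^{40}$. We first use Reif's random contraction \cite{Reif84}: every vertex flips a coin, and each tail with a head neighbor merges into one such neighbor. A non-isolated vertex disappears with probability at least $1/4$. With packed trials, each iteration removes at least $1/8$ of the vertices w.h.p. After $O(\log b_{\ell_0})=O(\log D+\log\log\log n)$ iterations, we can give all vertices level $\max\{\ell,\ell_0\}$ and have a leveled graph of size $O(S)$.

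Now perform $t=\log D+\ell'-\ell$ basic steps. The size remains $O(S)$ because $t\le b_{\ell_0}^{0.03}$. By Lemma~\ref{lem:progress}, a component that still has a vertex of level below $\ell'$ lies within distance $5$ of that vertex. Map every vertex to the smallest vertex within distance $10$. These components become isolated vertices, and we set them aside. All remaining vertices have level at least $\ell'$. For $\ell'=\ell_\infty$ there are $O(S/n^3)<1$ of them.
\end{proof}

\section{Oracles from Edge Samples}\label{sec:oracles}

\subsection{Setup}\label{sec:setup}

In this section and the next, $D$ is a power of two with $D_0\le D\le\log^{0.1}n$, where $D_0$ is a large constant. Put
\[
K\coloneqq2^{(\log\log n)^4},\qquad M_0\coloneqq4S/K .
\]
The graph $G$ has at most $S$ edges, at most $M_0$ vertices, and diameter at most $D$. All sizes $M$ are at least $M_0$. We use three integers:
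\begin{itemize}
\item $\ell_K=O(\log\log\log n)$ is the least level with budget at least $K$;
\item $\sigma=O(\log D)$ is the least integer with $1.01^\sigma\ge2D^3$;
\item the cap $\ell^*=\Theta(\log\log n)$ is the largest level with budget at most $n^{\delta/D^4}$.
\end{itemize}
Note that $\ell_\infty-\ell^*=O(\log D)$.

\paragraph{Parameters of a level.}
Fix $\ell$ with $\ell_K+\sigma\le\ell\le\ell^*$, and put
\[
b\coloneqq b_\ell,\qquad q\coloneqq b^{-1/D^3},\qquad p\coloneqq q^D/2,\qquad \theta\coloneqq b^{-35},\qquad\Lambda\coloneqq b^{40}.
\]
We have $1/q\ge b_{\ell-\sigma}^2\ge Kb_{\ell-\sigma}$. Thus $b\ge K^{D^3}$, and any quantity $(\log n)^{O(D)}$ is at most $b^{1/D}$. Since $1/p=2b^{1/D^2}$ and $D$ is large,
\begin{equation}\label{eq:params}
(3/p)^{\log D+1}\le b,\qquad p\theta/2\ge b^{-36},\qquad b^{4000\log D}\le n^{\delta/D^3}.
\end{equation}

\paragraph{The hidden forest.}
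For the analysis only, fix a rooted breadth-first spanning forest of $G$. Let $\dep(z)\le D$ be the depth of $z$. Every vertex counts as its own ancestor and descendant.

A \emph{sample} contains each edge of $G$ independently with probability $q$. Given a sample, $A(z)$ is the set of descendants of $z$ whose tree path to $z$ lies in the sample. The \emph{strength} $\omega(z)$ is the largest power of two with
\[
\Pr\big[\,|A(z)|<\omega(z)\,\big]\le n^{-c}.
\]
Strengths are not random. If $|A(z)|\ge x$ with probability at least $1-n^{-c}$, then $\omega(z)\ge x/2$.

The \emph{profile} of $y$ is the sequence of strengths along the path from the root to $y$. For $0\le j\le\dep(y)$, let $\omega_j(y)$ be the largest strength of an ancestor of $y$ of depth at least $j$. For $j<0$, let $\omega_j(y)=\infty$. So $\omega_j(y)$ is non-increasing in $j$ and depends on $y$ only through its profile.

\subsection{The Grouping}

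\begin{lemma}\label{lem:group}
Let $X$ be a list of at most $n^3$ vertices from one component, with repetitions allowed. Its entries can be partitioned into at most $b$ \emph{groups} with the following properties. The entries of a group $Q$ have the same profile and a common ancestor $z$, called the \emph{apex} of $Q$. For a sample independent of $X$, with probability at least $1-n^{-c}$, at least $p|Q|$ entries of $Q$ lie in $A(z)$.
\end{lemma}

\begin{proof}
First split $X$ by profile into $(\log n)^{O(D)}$ parts. Let $\tau=16c\,q^{-D}\ln n$. We process each part by visiting the root.

When we visit $z$, the copies of $z$ itself form a group with apex $z$. They always lie in $A(z)$. Next, put the children of $z$ whose subtrees contain entries into $O(\log n)$ buckets: for each power of two $w$, one bucket holds the children with at least $w$ and fewer than $2w$ entries in their subtrees. If a bucket has at least $\tau$ children, all entries in their subtrees form one group with apex $z$. Otherwise we visit each child in the bucket.

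A visit creates $O(\log n)$ groups and causes $O(\tau\log n)$ visits one level deeper. Hence there are at most $(\log n)^{O(D)}q^{-D^2}\le b^{2/D}\le b$ groups in all.

Consider a group $Q$ that comes from a bucket. For each child in the bucket, count the entries in its subtree that lie in $A(z)$. These counts lie in $[0,2w]$. They are independent, since they depend on disjoint sets of edges. Their sum has mean at least $q^D|Q|\ge q^D\tau w$. By the Chernoff bound, it falls below $q^D|Q|/2$ with probability at most $\exp(-q^D\tau/16)=n^{-c}$.
\end{proof}

\subsection{The Labeling}

Fix a \emph{list bound} $L\ge\Lambda^3$ and a \emph{target} $B'\le b_{\ell^*}$. A \emph{labeling} consists of the following safe data.
\begin{itemize}
\item A set of \emph{labels}. A label is a vertex together with a \emph{weight} in $(0,B']$. Labels of weight $B'$ are \emph{leaders}.
\item A partial map $f$ from $V(G)$ to labels. We write $\wt(y)$ for the weight of $f(y)$, or $0$ if $f(y)$ is undefined.
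\item A list $\lst(y)$ of vertices for each $y$. It is stored as $\tO(1)$ pointers to shared sublists.
\end{itemize}
We will keep the total weight of all labels at $\tO(M)$, so heavy labels are rare. For the analysis, a labeling also has a \emph{main sample}, a set of \emph{bad} vertices, and for each vertex $z$ a set of vertices called the \emph{keys} of $z$. The keys are the names for $z$ from the overview. Keys and bad vertices may depend on all the random choices of the labeling, and the algorithm need not know them.

\begin{definition}\label{def:reach}
A labeling has \emph{reach} $\rho$ if each vertex has at most $\rho$ keys and the following holds in its main sample. For every $z$ with $\omega(z)\ge L$ and every $y\in A(z)$ that is not bad,
\begin{enumerate}
\item[(a)] $\lst(y)$ contains a key of an ancestor of $z$, or
\item[(b)] $\wt(y)\ge\min\big\{B',\ \Lambda\cdot\max\{\omega_{\dep(z)-\rho+1}(y),\ b^{\rho-1}\omega(z)\}\big\}$.
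\end{enumerate}
\end{definition}

We first obtain reach $1$. Suppose that steps of gain $g\ge1$ are available from level $\ell-\sigma$ upward, and that
\begin{equation}\label{eq:target}
B'\le b_{\min\{\ell+g\log D,\ \ell^*\}}.
\end{equation}

\begin{framed}
\noindent\textsc{label}:
\begin{enumerate}
\item Draw the main sample, and give the ends of its edges level $\ell-\sigma$. Perform $2\log D+\sigma$ steps of gain $g$ on this graph. Let $F$ be the result and $\pi$ the composite map. Below, $y$ ranges over the ends of sampled edges.
\item Call a vertex of $F$ \emph{high} if its level has budget at least $B'$. If $\pi(y)$ is within distance $5$ of a high vertex, offer one such vertex to $y$ as a label of weight $B'$.
\item For each power of two $\Gamma$ with $L\le\Gamma\le|V(G)|$, in parallel:
\begin{enumerate}
\item Make each $y$ a \emph{source} with probability $C\log n/\Gamma$. Each vertex of $F$ within distance $10$ of the image of a source picks one such source. Two sources are \emph{linked} if they were picked by adjacent vertices of $F$.
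\item The \emph{ball} of a source consists of the sources within $5$ links of it. A source whose ball has at most $\Lambda$ members stores the ball. The other sources are \emph{crowded}.
\item Mark each source with probability $C\log n/\Lambda$. Each crowded source finds a marked source in its ball.
\item Let $s$ be the source picked by $\pi(y)$, if there is one. If $s$ is not crowded, append its ball to $\lst(y)$. Otherwise offer its marked source to $y$ as a label of weight $\min\{B',\Gamma\Lambda\}$.
\end{enumerate}
\item Let $f(y)$ be a heaviest label offered to $y$.
\end{enumerate}
\end{framed}

W.h.p.\ the sample has at most $2qS$ edges, and so at most $4qS\le M_0/b_{\ell-\sigma}$ ends. Thus line 1 starts from a leveled graph of size $M_0$.

\begin{lemma}\label{lem:label}
Let $F$ have size $M$. W.h.p.\ \textsc{label} gives a labeling of reach $1$ with no bad vertices, lists of length $O(\Lambda\log n)$, and total weight $\tO(M)$. Lines 2--4 take $O(1)$ rounds and $\tO(M)$ memory.
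\end{lemma}

\begin{proof}
There are at most $M/B'$ high vertices. For each $\Gamma$, w.h.p.\ there are $\tO(M/\Gamma+1)$ sources and $\tO(M/(\Gamma\Lambda)+1)$ marked sources, and every crowded ball contains a marked source. So the total weight is $\tO(M+B')=\tO(M)$. We grow balls one link at a time, truncating them at $\Lambda+1$ members, and only sources with at most $\Lambda$ links merge the balls of their neighbors. This takes $O(\Lambda^2)$ words per source, which is $\tO(M)$ in total.

Let $\omega(z)\ge L$. W.h.p.\ $|A(u)|\ge\omega(u)$ for all $u$. In particular $|A(z)|>1$, so $\pi$ is defined on $A(z)$. Each $y\in A(z)$ is within distance $D$ of $z$ in the sample, and
\[
(\ell-\sigma)+g(\log D+\sigma)\ge\ell+g\log D .
\]
Apply Lemma~\ref{lem:progress} in both directions and use \eqref{eq:target}. We find that $\pi(y)$ and $\pi(z)$ are within distance $5$, or both are high. So if $\pi(z)$ is high, every $y\in A(z)$ gets weight $B'$, and (b) holds.

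Otherwise all of $\pi(A(z))$ lies within distance $5$ of $\pi(z)$. Let $\Gamma$ be the largest power of two not exceeding $|A(z)|$. W.h.p.\ $A(z)$ contains a source for this $\Gamma$. Then every vertex within distance $5$ of $\pi(z)$ picks a source. Define the key of $z$ to be the source picked by $\pi(z)$.

Let $y\in A(z)$, and let $s$ be the source picked by $\pi(y)$. A shortest path from $\pi(y)$ to $\pi(z)$ shows that the key lies in the ball of $s$. If $s$ is not crowded, (a) holds. If it is crowded, then $\wt(y)\ge\min\{B',\Gamma\Lambda\}$. Every $u$ on the tree path from $y$ to $z$ has $A(u)\subseteq A(z)$, and hence $\omega(u)\le\Gamma$. So $\Gamma\ge\omega_{\dep(z)}(y)\ge\omega(z)$, and (b) holds.
\end{proof}

\subsection{The Composition}

We now combine two independent labelings $\mathcal L_1,\mathcal L_2$ so that their reaches add. Subscripts on $f$, $\wt$, $\lst$ and $A$ indicate the labeling.

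\begin{framed}
\noindent$\textsc{compose}(\mathcal L_1,\mathcal L_2)$: start from $\mathcal L_1$. For each label $a$ of weight at least $L$ in the image of $f_1$:
\begin{enumerate}
\item Draw $\Lambda$ independent uniform \emph{probes} from $f_1^{-1}(a)$.
\item Concatenate the lists $\lst_2(y')$ of the probes $y'$. Append the result, by a pointer, to the list of every $y\in f_1^{-1}(a)$.
\item Give every such $y$ the heaviest among $a$ and the labels $f_2(y')$ of the probes.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:compose}
Let $\mathcal L_i$ have reach $\rho_i$, lists of length at most $\lambda_i$, total weight $w_i=\tO(M)$, and at most $\beta_i$ bad vertices. Suppose that $\Lambda\lambda_2\le L$. W.h.p.\ their composition has reach $\rho_1+\rho_2$, lists of length at most $\lambda_1+\Lambda\lambda_2$, total weight at most $w_1+w_2$, and at most
\[
\beta_1+(2/p)\beta_2+M/b^{33}
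\]
bad vertices. It is computed in $O(1)$ rounds and $\tO(M)$ memory.
\end{lemma}

\begin{proof}
At most $w_1/L$ labels draw probes, and each stores at most $L$ entries. This gives the memory bound. The bounds on lengths and weights are immediate. The main sample of the composition is that of $\mathcal L_1$. The keys of a vertex are its keys in both labelings.

\emph{Bad vertices.}
For every label $a$ of $\mathcal L_1$, partition $f_1^{-1}(a)$ by Lemma~\ref{lem:group}. These groups are independent of $\mathcal L_2$. Call a group \emph{small} if its size is less than $\theta$ times the weight of $a$, or less than $\theta|f_1^{-1}(a)|$. Call it \emph{tainted} if more than a $p/2$ fraction of it is bad in $\mathcal L_2$. Declare a vertex bad if it is bad in $\mathcal L_1$ or lies in a small or tainted group. The small groups contain at most $b\theta(w_1+|V(G)|)\le M/b^{33}$ vertices. The tainted groups contain at most $(2/p)\beta_2$.

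\emph{A higher ancestor.}
Let $\omega(z)\ge L$, and let $y\in A_1(z)$ not be bad. If (a) holds for $y$ in $\mathcal L_1$, or if $\wt_1(y)=B'$, we are done. Otherwise, with $j=\dep(z)-\rho_1+1$,
\[
\wt_1(y)\ge\Lambda\max\{\omega_j(y),\ b^{\rho_1-1}\omega(z)\}\ge L .
\]
So $a=f_1(y)$ draws probes. Let $Q$ be the group of $y$ and $z'$ its apex. The entries of $Q$ are distinct vertices, and $Q$ is not small. By Lemma~\ref{lem:group} and \eqref{eq:params},
\begin{equation}\label{eq:higher}
\omega(z')\ \ge\ p|Q|/2\ \ge\ \wt_1(y)/b^{36}\ \ge\ b^4\max\{\omega_j(y),\ b^{\rho_1-1}\omega(z)\}.
\end{equation}
Thus $z'$ is an ancestor of $y$ whose strength exceeds $\omega_j(y)$. It follows that $\dep(z')<j$, that is, $\dep(z')\le\dep(z)-\rho_1$. As $z$ is also an ancestor of $y$, the vertex $z'$ is an ancestor of $z$. Also $\omega(z')\ge b^{\rho_1}\omega(z)\ge L$ by \eqref{eq:higher}.

\emph{Continuing from $z'$.}
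W.h.p.\ at least $p|Q|$ members of $Q$ lie in $A_2(z')$. Since $Q$ is neither tainted nor small, at least $p|Q|/2\ge b^{-36}|f_1^{-1}(a)|$ of these are not bad in $\mathcal L_2$. W.h.p.\ one of the $b^{40}$ probes is such a member $y'$. Apply Definition~\ref{def:reach} to $y'$ and $z'$ in $\mathcal L_2$.

In case (a), $\lst_2(y')$ contains a key of an ancestor of $z'$. This is also an ancestor of $z$, and the key is appended to the list of $y$.

In case (b), the new weight of $y$ is at least
\[
\min\big\{B',\ \Lambda\max\{\omega_{j'}(y'),\ b^{\rho_2-1}\omega(z')\}\big\},\qquad j'=\dep(z')-\rho_2+1 .
\]
The vertices $y$ and $y'$ have the same profile, so $\omega_{j'}(y')=\omega_{j'}(y)$. Moreover $j'\le\dep(z)-(\rho_1+\rho_2)+1$ and $b^{\rho_2-1}\omega(z')\ge b^{\rho_1+\rho_2-1}\omega(z)$. This is (b) for reach $\rho_1+\rho_2$.
\end{proof}

\subsection{Short and Long Oracles}

\begin{definition}\label{def:oracle}
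An \emph{oracle} of size $M$ for level $\ell$, with list bound $L$ and target $B'$, is a labeling with lists of length at most $L$, at most $2D$ keys per vertex, at most $M/b^{32}$ bad vertices, and at most $M/B'$ leaders. For every $z$ with $\omega(z)\ge L$ and every $y\in A(z)$ that is not bad, $\lst(y)$ must contain a key of an ancestor of $z$, or $f(y)$ must be a leader.

The oracle is \emph{short} if $L=b^{120}$, and \emph{long} if $L=b^{80\log D}$.
\end{definition}

Long oracles have far targets, but their lists are too long for a vertex with budget $b^{O(1)}$ to read. Short oracles will bridge this gap.

\begin{lemma}\label{lem:oracle}
Let $B'$ satisfy \eqref{eq:target}, and let line 1 of \textsc{label} produce graphs of size $M$. From at most $2D$ independent runs of \textsc{label} we can w.h.p.\ build a long oracle of size $\tO(M)$ with target $B'$, in $O(\log D)$ further rounds and $\tO(M)$ memory. If also $B'\le b^{4000\log D}$, the same holds for a short oracle.
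\end{lemma}

\begin{proof}
For a long oracle, compose $2D$ labelings along a complete binary tree of height $\log D+1$. The lists have length $O(\Lambda\log n)(1+\Lambda)^{\log D+1}\le\Lambda^{2\log D}=L$. By induction, at height $i$ there are at most $(3/p)^iM/b^{33}$ bad vertices. By \eqref{eq:params} this is at most $M/b^{32}$ at the top. The reach is $\rho=2D$, so $\dep(z)-\rho+1<0$, and (b) says that $\wt(y)=B'$.

For a short oracle, compose $\rho=4000\log D+1\le2D$ labelings one after another, each time using a fresh labeling as $\mathcal L_2$. The lists have length $O(\rho\Lambda^2\log n)\le\Lambda^3=L$. Since $\beta_2=0$ each time, at most $\rho M/b^{33}\le M/b^{32}$ vertices are bad. As $b^{\rho-1}\ge B'$, (b) again says that $\wt(y)=B'$.

In both cases the length bounds give $\Lambda\lambda_2\le L$ in every composition. The total weight is $\tO(M)$, so there are $\tO(M)/B'$ leaders.
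\end{proof}

\section{Steps of Large Gain}

We keep the setup of \S\ref{sec:setup}, and put $h\coloneqq3D^2$.

\subsection{The Covering}

\begin{definition}\label{def:cover}
A \emph{covering instance} with budget $B\ge b$ consists of a set $U$ of at most $M$ vertices, a safe map $\cl$ on $U$ with at most $M/B$ values, and a set of \emph{demands} $(a,x)$, where $x\in U$ and $a$ is in the component of $x$. Each $x$ is the second coordinate of at most $b^3$ demands, and at most $M/\sqrt B$ vertices occur as first coordinates.

A \emph{cover} with target $B'$ consists of the following safe data:
\begin{itemize}
\item sets $Z(a)$ with $|Z(a)|\le B^{1/12}$;
\item sets $W(x)$ with $|W(x)|\le h$ and $|\bigcup_xW(x)|\le2hM/B$;
\item a set of \emph{promoted} vertices of $U$, each assigned one of $\tO(M)/B'$ \emph{leaders};
\item an explicit set of at most $M/b^{24}$ \emph{failed} demands.
\end{itemize}
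For every demand $(a,x)$ that has not failed, $x$ is promoted or $Z(a)\cap W(x)\ne\emptyset$.
\end{definition}

A cover with target $B'$ is also a cover with any smaller target. Both constructions below take $O(1)$ rounds and use $\tO(M)$ memory plus $O(1)$ words per demand. The first is ordinary leader selection.

\begin{lemma}\label{lem:simplecover}
If $B\le b^{6000}$, w.h.p.\ we can compute a cover with target $B^{13/12}$.
\end{lemma}

\begin{proof}
Let $W(x)=\{\cl(x)\}$. Make each value of $\cl$ a leader with probability $CB^{-1/12}\log n$. For each $a$, consider the set of values $\cl(x)$ over its demands $(a,x)$. If this set has at most $B^{1/12}$ members, let it be $Z(a)$. Otherwise it contains a leader w.h.p., and we promote all these $x$ to that leader. A vertex offered several leaders keeps one. No demand fails.
\end{proof}

The second construction uses an oracle with list bound $L$ and requires $B=L^{50}$. Thus $B=b^{6000}$ for a short oracle and $B=b^{4000\log D}$ for a long one. In both cases $B\le n^{\delta/D^3}$ by \eqref{eq:params}.

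\begin{framed}
\noindent\textsc{cover}:
\begin{enumerate}
\item Split the preimages of $\cl$ into at most $2M/B$ \emph{pieces} of at most $B$ vertices each. Choose a uniformly random representative in each piece. Let $\rep(x)$ be the representative of the piece of $x$.
\item For each $a$, let $X_a$ be the list with one entry $\rep(x)$ for each demand $(a,x)$. Draw $L^2$ independent uniform probes from $X_a$. Let $Z(a)$ consist of the probes and the members of their oracle lists. If the label of some probe is a leader, promote to that leader every $x$ with a demand $(a,x)$. Otherwise call the demands of $a$ \emph{open}.
\item Each piece draws $b^{70}$ independent uniform samples from its open demands $(a,x)$, if it has any, and gathers their sets $Z(a)$ on one machine. It finds a set of at most $h$ gathered vertices that meets the largest number of these sets, counted with multiplicity. This is $W(x)$ for every $x$ in the piece.
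\item For each open demand $(a,x)$, look for a member of $Z(a)\cap W(x)$ by the test described below. The demand fails if none is found.
\end{enumerate}
\end{framed}

\begin{lemma}\label{lem:cover}
Take a short or long oracle of size $M$ with target $B'$, and a covering instance with $B=L^{50}$ that is independent of the oracle. W.h.p.\ \textsc{cover} computes a cover with target $B'$.
\end{lemma}

\begin{proof}
We have $|Z(a)|\le L^4\le B^{1/12}$, so all these sets together take $O(M)$ words. A piece gathers at most $b^{70}L^4\le B$ words, which fit on one machine. Its exhaustive search examines at most $B^h\le n$ sets. The bounds on $W$ and on the leaders are immediate. It remains to describe the test and to count the failed demands. There are at most $b^3M$ demands.

\emph{A good choice of $W$ exists.}
Let $W^*(x)$ consist of $\rep(x)$ and all keys of all ancestors of $\rep(x)$. This set is the same throughout a piece, and its size is at most $1+2D(D+1)\le h$. We claim that w.h.p.\ $Z(a)$ meets $W^*(x)$ for all but $2M/b^{28}$ open demands $(a,x)$.

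Call a vertex \emph{frequent} in $X_a$ if it accounts for at least a $1/(\Lambda L)$ fraction of the entries. W.h.p.\ every frequent vertex is probed, which settles the demands whose entries are frequent. Partition the other entries of $X_a$ by Lemma~\ref{lem:group}. The groups are independent of the oracle. Call a group \emph{small} if it has fewer than $\theta|X_a|$ entries, and \emph{tainted} if more than a $p/2$ fraction of its entries are bad vertices.

Let $Q$ be a group that is neither, with apex $z$. With probability at least $1-n^{-c}$, a sample puts at least $p|Q|\ge p\theta|X_a|$ entries of $Q$ in $A(z)$. None of them is frequent, so then $|A(z)|\ge p\theta\Lambda L\ge2L$. Hence $\omega(z)\ge L$. W.h.p., in the main sample of the oracle, at least $p|Q|/2\ge b^{-36}|X_a|$ entries of $Q$ lie in $A(z)$ and are not bad, and one of them is probed. If the demands of $a$ are open, Definition~\ref{def:oracle} shows that $Z(a)$ contains a key of an ancestor of $z$. This key lies in $W^*(x)$ for \emph{every} demand $(a,x)$ whose entry is in $Q$.

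Over all $a$, the small groups have at most $b\theta\cdot b^3M=M/b^{31}$ entries. For the tainted groups, condition on the oracle and use the randomness of the representatives. A piece $P$ with $\beta$ bad vertices has a bad representative with probability $\beta/|P|$, and it has at most $b^3|P|$ demands. So the expected number of demands with a bad representative is at most $b^3M/b^{32}=M/b^{29}$. The pieces are independent, each has at most $b^3B\le n^{0.1}$ demands, and $M/b^{29}\ge n^{0.8}$. By the Chernoff bound the number is at most $2M/b^{29}$ w.h.p. So the tainted groups have at most $(2/p)\cdot2M/b^{29}\le M/b^{28}$ entries. This proves the claim.

\emph{The search finds one.}
Fix a piece and a set of at most $h$ vertices. Compare the fraction of sampled demands whose $Z(a)$ it meets with the same fraction among all open demands of the piece. By Hoeffding's inequality they differ by more than $b^{-30}$ with probability at most $2\exp(-2b^{10})$. There are only $n^{O(h)}$ sets, so w.h.p.\ this happens for none of them. On the sample, $W$ does at least as well as $W^*$. So in total $W$ misses at most $2b^{-30}\cdot b^3M=2M/b^{27}$ more open demands than $W^*$ does.

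\emph{The test.}
We can spend only $O(1)$ words per demand, so we cannot copy $W(x)$ to each one. Instead, each piece draws its own pairwise independent hash function with $\lfloor(\log n)/h\rfloor$-bit values. The function and the hash values of $W(x)$ fit in $O(1)$ words, which we attach to each demand of the piece. Sort the demands by $a$, placing $Z(a)$ before the demands of $a$. After copying $O(1)$ sets to each machine, every demand is on a machine that holds its $Z(a)$. That machine selects a member of $Z(a)$ with a matching hash value, if there is one. A single lookup then checks whether it really belongs to $W(x)$.

The test never accepts wrongly. It overlooks a common member only if a vertex of $Z(a)\setminus W(x)$ collides with a vertex of $W(x)$. This has probability at most $2hL^4n^{-1/h}\le b^{-30}$, because $2hL^4b^{30}\le B\le n^{1/h}$. The pieces are again independent, so w.h.p.\ at most $2M/b^{27}$ demands are affected.

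Altogether at most $2M/b^{28}+4M/b^{27}\le M/b^{24}$ demands fail.
\end{proof}

\subsection{The Step}

Let $H$ be a leveled graph with levels in $[\ell_K+\sigma,\ell^*]$. The step treats all levels in parallel. For level $\ell$ it works in the subgraph $H_{\le\ell}$ induced by the vertices of level at most $\ell$, and it uses the parameters of level $\ell$. Put $\ell^+=\min\{\ell+g,\ell^*\}$. The edges and levels requested in line 2 take effect only in line 3.

\begin{framed}
\noindent$\textsc{fast-step}(g)$:
\begin{enumerate}
\item Raise each vertex $v$ to the largest level $\ell\le\ell^*$ with $b_\ell\le\deg(v)$, if this is an increase.
\item For each level $\ell<\ell^*$ that occurs in $H$:
\begin{enumerate}
\item Let $U$ consist of the vertices within distance $11$ in $H_{\le\ell}$ of a vertex of level $\ell$. For $x\in U$, let $\cl(x)$ be such a vertex. Set $B\coloneqq b$.
\item While $B<b_{\ell^+}$, run \textsc{tier}.
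\item Join each $x\in U$ to $\cl(x)$, and request level $\ell^+$ for $\cl(x)$.
\end{enumerate}
\item Insert the requested edges and their ends. Give each vertex the highest level that it has or that was requested for it. Then $\textsc{pull}(11)$.
\end{enumerate}

\noindent\textsc{tier}:
\begin{enumerate}
\item Let $W_0(x)=\{\cl(x)\}$ for $x\in U$, and $Y_0(u)=\{u\}$ for $u\in\cl(U)$.
\item For $s=1,\dots,11$: create a demand $(a,x)$ whenever $a\in W_{s-1}(x')$ and $x,x'\in U$ are equal or adjacent in $H$. Compute a cover with sets $Z_s,W_s$ and target $B'$. Let $Y_s(u)=\bigcup_{a\in Y_{s-1}(u)}Z_s(a)$, where $Z_s(a)=\emptyset$ if $a$ has no demand.
\item Let $I=\bigcup_xW_{11}(x)$. Join each $x\in U$ to $\cl(x)$ and to $W_{11}(x)$. Join each $u\in\cl(U)$ to $Y_{11}(u)\cap I$. Request level $\ell$ for $\cl(U)\cup I$.
\item Join each $x$ with a failed demand to all vertices within distance $11$ of it in $H_{\le\ell}$.
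\item Let the new $U$ consist of the vertices within distance $11$ in $H_{\le\ell}$ of a vertex promoted in line 2. Let the new $\cl(x)$ be the leader of such a vertex. Set $B\coloneqq B'$.
\end{enumerate}
\end{framed}

The covers in a tier depend on its budget, as follows. Every call of \textsc{cover} uses a fresh oracle.
\begin{center}
\begin{tabular}{lll}
budget $B$ & cover & target $B'$\\ \hline
less than $b^{6000}$ & Lemma~\ref{lem:simplecover} & $\min\{B^{13/12},\,b^{6000}\}$\\
$b^{6000}$ & short oracle & $\min\{b^{4000\log D},\,b_{\ell^+}\}$\\
$b^{4000\log D}$ & long oracle & $b_{\ell^+}$
\end{tabular}
\end{center}
The number of tiers is bounded by an absolute constant, and each level uses at most $22$ oracles.

\begin{lemma}\label{lem:fast}
Let $H$ have size $M$. Suppose that the oracles above are available, have size $M$, and are independent of each other and of $H$. W.h.p.\ $\textsc{fast-step}(g)$ is a step of gain $g$, takes $O(1)$ rounds and $\tO(M)$ memory, and returns a graph of size $\tO(M)$ with levels at most $\ell^*$.
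\end{lemma}

\begin{proof}
\emph{Resources.}
At most $2M/b_\ell$ vertices have degree at least $b_\ell$, so line 1 at most triples the size. Afterwards, for $\ell<\ell^*$, all degrees in $H_{\le\ell}$ are below $b^{1.01}$.

At the start of each tier, $\cl$ has $\tO(M)/B$ values. For the first tier this follows from the size of $H$, and for later tiers from the bound on leaders. Since there are $O(1)$ tiers, we may enlarge $M$ by a polylogarithmic factor before each one, so that $\cl$ has at most $M/B$ values. Each $x$ has at most $(b^{1.01}+1)h\le b^3$ demands, and at most $2hM/B\le M/\sqrt B$ vertices occur as first coordinates. So each instance satisfies Definition~\ref{def:cover}. It has $\tO(M)$ demands, and it is independent of the fresh oracle used for it.

The sets $Y_s(u)$ have total size at most $(M/B)B^{s/12}\le M$. Exploring to distance $11$ from a vertex costs at most $b^{12}$ words, so the failed demands cost $O(M)$ in total. Hence a tier takes $\tO(M)$ memory, requests $\tO(M)$ edges, and requests level $\ell$ for $\tO(M)/b_\ell$ vertices. Line 2(c) requests level $\ell^+$ for $\tO(M)/b_{\ell^+}$ vertices. Every new vertex is covered by one of these requests. Summing over $O(\log\log n)$ levels gives the bounds.

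\emph{Gain.}
Let $v_0,\dots,v_{11}$ be a walk, and let $\ell$ be its maximum level after line 1. It suffices to prove (i) or (ii) for this $\ell$, as line 1 only raises levels. The final \textsc{pull} sends every $v_i$ to level at least $\ell$. If $\ell=\ell^*$, this is (i).

Otherwise the walk lies in the initial set $U$ for level $\ell$. Consider a tier whose set $U$ contains the walk. If some $v_i$ is promoted, the next $U$ also contains the walk. If some $v_i$ has a failed demand, it is joined to $v_0$ and $v_{11}$, and (ii) holds.

Suppose that neither happens. We show by induction on $s$ that there is a vertex
\[
a_s\in W_s(v_s)\cap Y_s(\cl(v_0)).
\]
Take $a_0=\cl(v_0)$. Given $a_{s-1}$, the pair $(a_{s-1},v_s)$ is a demand in the $s$-th instance. It has not failed and $v_s$ is not promoted, so some $a_s$ lies in $Z_s(a_{s-1})\cap W_s(v_s)$. This completes the induction. Now $v_0,\cl(v_0),a_{11},v_{11}$ is a walk along requested edges, and its inner vertices get level at least $\ell$. So (ii) holds.

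In the only remaining case the walk lies in the final $U$. Then each $v_i$ is joined to a vertex of level at least $\ell^+$, and (i) holds.
\end{proof}

\section{Faster Connected Components Algorithm}

Define
\[
T(D)\coloneqq\log D\cdot\Big(1+\frac{\log\log\log n}{\log\log D}\Big).
\]
Note that $T(D)\ge\log D+\log\log\log n$.

\subsection{Building the Oracles}

Assume the setup of \S\ref{sec:setup}. A step of \emph{order} $0$ is a \textsc{basic-step}. For $j\ge1$, an oracle of order $j$ is built by Lemma~\ref{lem:oracle} from steps of order $j-1$. A step of order $j$ is $\textsc{fast-step}((\log D)^j)$ with oracles of order $j$. Steps and oracles of order $j$ are used only at levels at least $\ell_K+j\sigma$.

This recursion is well defined. An oracle of order $j$ for level $\ell$ starts its samples at level $\ell-\sigma\ge\ell_K+(j-1)\sigma$. By \eqref{eq:target} with $g=(\log D)^{j-1}$, it supports every target that a step of gain $(\log D)^j$ asks for.

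Let $J$ be the least integer with $(\log D)^J\ge\ell^*$, and put $\hat\ell\coloneqq\ell_K+J\sigma$. Since $\ell^*=\Theta(\log\log n)$, both $J\log D$ and $\hat\ell$ are $O(T(D))$.

\begin{lemma}\label{lem:build}
Suppose that $\hat\ell\le\ell^*$. W.h.p., any $\log n$ independent oracles of order $J$ can be built in $O(T(D))$ rounds and $O(S)$ memory. They have size $M_0\cdot2^{O((\log\log n)^3)}$.
\end{lemma}

\begin{proof}
An oracle of order $j$ uses at most $2D$ samples and performs $O(\log D)$ steps on each. For each step we provide $22$ oracles of order $j-1$ at every level that it might use, or none if $j=1$. This makes $O(D\log D\cdot\ell^*)\le\log n$ oracles of order $j-1$. So at most $(\log n)^J$ oracles of each order are needed. We give each one its own random bits and its own lower-order oracles. This provides the independence required in Lemmas~\ref{lem:oracle} and~\ref{lem:fast}.

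An oracle depends only on $G$, its parameters and these random bits. It does not depend on the graph on which it is later used. We can therefore build all oracles of order $1$ simultaneously, then all oracles of order $2$, and so on. Once the previous order is ready, a step takes $O(1)$ rounds. So each order takes $O(\log D)$ rounds, and the total is $O(J\log D)$.

Each step, and each use of Lemma~\ref{lem:oracle}, multiplies the largest size so far by a fixed power of $\log n$. Hence all sizes are at most
\[
M_0(\log n)^{O(J\log D)}=M_0\cdot2^{O((\log\log n)^3)}.
\]
The number of samples and oracles is also $2^{O((\log\log n)^3)}$. Since $M_0=4S/2^{(\log\log n)^4}$, together they use $o(S)$ memory. Each machine draws its share of all samples from the edges of $G$ that it holds. As $q\le1/K$, the result fits in its memory w.h.p.
\end{proof}

\subsection{Algorithmic Framework}

A fast step needs polylogarithmically many words per edge, so we cannot run it on the input itself. We first sparsify the input with a single cover, which needs only $O(1)$ words per edge. Our bounds count bad \emph{vertices}, and a bad vertex may carry many edges. We therefore spread the edges of each vertex over auxiliary vertices, called ports.

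\begin{framed}
\noindent Faster Connected Components algorithm, given a power of two $D\ge\max\{D_0,d+2\}$:
\begin{enumerate}
\item If $D>\log^{0.1}n$ or $\hat\ell\ge\ell^*$, compute the components by Lemma~\ref{lem:reduce} and stop.
\item Let $b=b_{\hat\ell}$ and $B=b^{4000\log D}$. By Lemma~\ref{lem:reduce}, reduce the input to a graph $G_1$ with at most $S/2$ edges and $S/(KB)$ vertices, enlarging $S$ by a constant factor if necessary.
\item Attach $\lceil\deg(u)/K\rceil$ new pendant vertices, the \emph{ports} of $u$, to each vertex $u$ of $G_1$. Assign the edges of $G_1$ at $u$ to its ports, at most $K$ to each. Call the resulting graph $G$, and build for it the oracles of order $J$ needed below.
\item \textsc{sparsify}, obtaining a leveled graph $H$.
\item Perform $\log D+3$ steps of order $J$ on $H$, with composite map $\pi$.
\item Map each $u\in V(G_1)$ to a vertex of level $\ell^*$ within distance $5$ of $\pi(u)$, if there is one. Otherwise map it to the smallest $v\in V(G_1)$ with $\pi(v)$ within distance $5$ of $\pi(u)$. Send the ports of $u$ to the same place. Apply this map to $G$ and set aside isolated vertices.
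\item Finish by Lemma~\ref{lem:reduce}, from level $\ell^*$ to level $\ell_\infty$.
\end{enumerate}

\noindent\textsc{sparsify}:
\begin{enumerate}
\item Let $U$ be the set of ports, and let $\cl(x)$ be the vertex to which $x$ is attached. For each edge $\{u,v\}$ assigned to a port $x$ of $u$, create the demand $(v,x)$.
\item Run \textsc{cover} with a long oracle for level $\hat\ell$ and target $b_{\ell^*}$.
\item Start $H$ with the vertices of $G_1$ and no edges. Join each $v$ to $Z(v)$. For each port $x$, join $\cl(x)$ to $W(x)$, to the leader of $x$ if $x$ is promoted, and to every $v$ such that $(v,x)$ failed. Give the leaders level $\ell^*$ and all other vertices level $\hat\ell$.
\end{enumerate}
\end{framed}

\subsection{Correctness and Running Time}

Suppose that the algorithm does not stop in line 1. The graph $G$ has at most $3S/K$ vertices, at most $S$ edges, and diameter at most $d+2\le D$. So the setup of \S\ref{sec:setup} holds. Lines 4 and 5 need $O(\ell^*\log D)\le\log n$ oracles, so Lemma~\ref{lem:build} applies. The target $b_{\ell^*}$ is allowed because $(\log D)^J\ge\ell^*$. Let $M$ be the size of these oracles.

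\begin{lemma}\label{lem:sparsify}
W.h.p.\ \textsc{sparsify} takes $O(1)$ rounds and $O(S)$ memory, and $H$ has size $\tO(M)$. In $H$, each $u\in V(G_1)$ is within distance $4D$ of a vertex of level $\ell^*$, or within distance $4D$ of every vertex of its component of $G_1$.
\end{lemma}

\begin{proof}
Each port has at most $K\le b^3$ demands. The values of $\cl$ and the first coordinates are vertices of $G_1$, and there are at most $M/B$ of those. So Lemma~\ref{lem:cover} applies, and it uses $\tO(M)+O(S)=O(S)$ memory. The graph $H$ has $\tO(M)$ edges and $\tO(M)/b_{\ell^*}$ leaders. It has at most $(1+B^{1/12}+2h)M/B\le M/b$ other vertices. This gives its size.

Follow a shortest path in $G_1$ from $u$ to any $v$ in its component. Let $(u',v')$ be the next edge, assigned to the port $x$ of $u'$. If $x$ is promoted, $u'$ is joined in $H$ to a vertex of level $\ell^*$, and we stop. Otherwise $(v',x)$ failed or $Z(v')$ meets $W(x)$, so $u'$ and $v'$ are within distance $2$ in $H$. Thus we reach $v$ or level $\ell^*$ within distance $2D+1$.
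\end{proof}

\begin{lemma}\label{lem:known}
Given $D\ge\max\{D_0,d+2\}$, w.h.p.\ the algorithm computes the components in $O(T(D))$ rounds and $O(m+n)$ memory.
\end{lemma}

\begin{proof}
If the algorithm stops in line 1, it takes $O(\log D+\ell_\infty)$ rounds. When $D>\log^{0.1}n$, we have $\ell_\infty=O(\log D)$. When $\hat\ell\ge\ell^*$, we have $\ell_\infty\le\hat\ell+O(\log D)=O(T(D))$.

Otherwise, the least level with budget at least $KB$ is $\hat\ell+O(\log\log D)$, and it is at most $\ell_\infty$. So line 2 takes $O(T(D))$ rounds. Lines 3--5 take $O(T(D))$ rounds by Lemmas~\ref{lem:build}, \ref{lem:sparsify} and~\ref{lem:fast}. In line 5 the size and the memory stay below $M(\log n)^{O(\log D)}=o(S)$.

Consider a vertex $u$ in the second case of line 6, so that no vertex of level $\ell^*$ is within distance $5$ of $\pi(u)$. We performed $\log(4D)+1$ steps of gain at least $\ell^*$. By Lemma~\ref{lem:progress}, every vertex within distance $4D$ of $u$ in $H$ has its image within distance $5$ of $\pi(u)$. In particular, none of them has level $\ell^*$. By Lemma~\ref{lem:sparsify} they include the whole component of $u$ in $G_1$. So $u$ is mapped to the smallest vertex of that component.

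After line 6, therefore, each component has at most one vertex that is not of level $\ell^*$. Each remaining component has at least two vertices, so at most $2S/b_{\ell^*}$ vertices remain. Since $\ell_\infty-\ell^*=O(\log D)$, line 7 takes $O(\log D+\log\log\log n)$ rounds.
\end{proof}

\subsection{Proofs of Theorems~\ref{main} and~\ref{additive}}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $D_0\ge256$ to be a power of two, and try $D=D_0,D_0^2,D_0^4,\dots$. Abandon an attempt if it is about to exceed the round or memory bound of Lemma~\ref{lem:known}. This can be detected, since we count the items of each operation before creating them. Accept an attempt if the ends of every input edge have received the same component name. All our structures are safe even when $D$ is too small, so an accepted answer is correct.

By Lemma~\ref{lem:known}, w.h.p.\ we stop no later than the first attempt with $D\ge d+2$. For this $D$ we have $\log D=O(\log d)$, and hence $T(D)=O(T(d))$. Since $T(D^2)\ge\frac32T(D)$ for $D\ge256$, all attempts together take $O(T(d))$ rounds. The only exhaustive local computation is the search in \textsc{cover}, which examines at most $n$ sets.
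\end{proof}

\begin{proof}[Proof of Theorem~\ref{additive}]
Write $k=\log\log n$. If $\log d\ge k^{\varepsilon/2}$, then $\log k/\log\log d\le2/\varepsilon$, so $T(d)=O(\log d)$. Otherwise $T(d)\le k^{\varepsilon/2}(1+\log k)=O(k^\varepsilon)$.
\end{proof}

\end{document}
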